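\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb R}
\newcommand\cE{\mathcal E}
\newcommand\cS{\mathcal S}
\newcommand\one{\mathbf 1}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Sharp decay with an attractive Coulomb potential]{Sharp $L^{p'}\to L^p$ Decay and Strichartz Estimates for the Attractive Coulomb Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_Z=-\Delta-Z|x|^{-1}$ on $\R^3$, with $Z>0$. We determine, up to constants, the $L^{p'}\to L^p$ norm of $e^{-itH_Z}P_{\rm ac}(H_Z)$ for every $2\le p\le\infty$ and every $t\ne0$. The long-time rate has three regimes, with transitions at $p=6$ and $p=7$. The case $p=\infty$ is a recent theorem of Gao, Jia and Zhang, which we sharpen by showing that the norm is $Z/(4\pi|t|)+O(|t|^{-3/2})$. Although the decay is slower than the free one for every $p>2$, the homogeneous Strichartz estimates hold globally in time, including the endpoint.
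\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
This paper concerns the scattering part of the hydrogen evolution,
\[
U_Z(t)=e^{-itH_Z}P_{\rm ac}(H_Z),\qquad H_Z=-\Delta-\frac Z{|x|}\ \text{ on }L^2(\R^3),\qquad Z>0 .
\]
The free group maps $L^{p'}$ to $L^p$ with norm $c_p|t|^{-3(1/2-1/p)}$. This rate survives the addition of a rapidly decaying potential with a regular threshold \cite{JSS,BG}. For slowly decaying repulsive potentials, Mizutani \cite{M} proved global Strichartz estimates. Black, Toprak, Vergara and Zou \cite{BTVZ} obtained the free $L^1\to L^\infty$ rate for radial data in the repulsive Coulomb case.

An attractive tail changes the picture. Yafaev \cite{Y} and Fournais and Skibsted \cite{FS} showed that the local decay is then only $|t|^{-1}$. Hoshiya and Taira \cite{HT} proved dispersive and Strichartz estimates in one dimension, and left Strichartz estimates in higher dimensions open. The closest result to ours is that of Gao, Jia and Zhang \cite{GJZ}, who proved
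\begin{equation}\label{GJZ}
\|U_Z(t)\|_{L^1\to L^\infty}\le C\big(|t|^{-3/2}+Z|t|^{-1}\big),
\end{equation}
together with a lower bound $cZ|t|^{-1}$ for large $Z^2|t|$. Interpolation with unitarity gives the long-time rate $|t|^{-(1-2/p)}$ from $L^{p'}$ to $L^p$. We show that this rate can be improved for every $2<p<\infty$, and we find the optimal one.

\subsection{Main results}
\begin{theorem}\label{main}
For $2\le p\le\infty$ put
\[
\kappa(p)=\max\Big\{\frac1{12}-\frac1{6p},\ \frac16-\frac2{3p},\ \frac12-\frac3p\Big\}.
\]
For all $Z>0$ and $t\neq0$, with constants depending only on $p$,
\begin{equation}\label{law}
\|U_Z(t)\|_{L^{p'}\to L^p}\sim |t|^{-3(\frac12-\frac1p)}\,(1+Z^2|t|)^{\kappa(p)} .
\end{equation}
Moreover, there is an absolute constant $C$ such that
\begin{equation}\label{const}
\Big|\,\|U_Z(t)\|_{L^1\to L^\infty}-\frac Z{4\pi|t|}\Big|\le C|t|^{-3/2}.
\end{equation}
\end{theorem}

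\begin{theorem}\label{stri}
Let $2\le p\le6$ and $\frac2q+\frac3p=\frac32$. With $C$ independent of $Z>0$,
\[
\|U_Z(t)f\|_{L^q(\R;L^p(\R^3))}\le C\|f\|_{L^2}.
\]
\end{theorem}

\begin{remark}
For $Z=1$ and $t\ge1$, \eqref{law} reads
\begin{equation}\label{three}
\|U_1(t)\|_{L^{p'}\to L^p}\sim
\begin{cases}
t^{-\frac{17}{12}(1-\frac2p)},&2\le p\le6,\\
t^{-\frac43+\frac7{3p}},&6\le p\le7,\\
t^{-1},&7\le p\le\infty.
\end{cases}
\end{equation}
At $p=6$ this is $t^{-17/18}$, against $t^{-2/3}$ from \eqref{GJZ}. The last regime comes from the zero-energy spectral density. The other two come from focusing: Kepler orbits leaving $y$ reconverge on the ray opposite to $y$, most strongly when $|y|\sim t^{2/3}$. For losses caused by focusing on cones, see \cite{T,JZ}.
\end{remark}

\begin{remark}
The proof does not use \eqref{GJZ}. While \cite{GJZ} starts from Hostler's integral representation of the Green function, we use the closed formula of Hostler and Pratt \cite{HP}, which makes the problem one-dimensional. This reduction is the quantum form of Lambert's theorem; see \cite{KKK} for its semiclassical use. It lets us apply a WKB description of the spectral density, as \cite{HT} does on the line.
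\end{remark}

\subsection{Organization of the paper}
Section 2 describes the spectral measure. Section 3 contains the pointwise asymptotics of the propagator and the upper bounds in Theorem \ref{main}. The lower bounds are in Section 4, and Theorem \ref{stri} is proved in Section 5.

\subsection{Notation}
The kernels satisfy $K_Z(t;x,y)=Z^3K_1(Z^2t;Zx,Zy)$ and $K_Z(-t)=\overline{K_Z(t)}$. We therefore take $Z=1$, drop the subscript, and assume $t>0$ outside Section 5.

The symbol $\|k\|_{p'\to p}$ denotes the norm of the operator with kernel $k$, and $\langle\tau\rangle=(1+\tau^2)^{1/2}$. We fix an even function $\chi\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$, and put $\psi(\tau)=\chi(\tau)-\chi(2\tau)$. Bounds on ``all derivatives'' are meant up to a fixed order, which can be taken as large as we wish.

\section{The spectral measure}
For $x,y\in\R^3$ set
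\[
r=|x|,\quad s=|y|,\quad L=r+s,\quad d=|x-y|,\quad a=\frac{L+d}2,\quad b=\frac{L-d}2 .
\]
Then $0\le b\le a$, $a\sim L$, and $4ab=rs|\hat x+\hat y|^2$, where $\hat x=x/r$.

\subsection{The Coulomb Green function}
Let $\phi(E,\rho)$ solve $-\phi''-\phi/\rho=E\phi$ with $\phi(0)=0$ and $\phi'(0)=1$. For $\Im E>0$ let $\tilde\phi$ be the square-integrable solution with $\tilde\phi(0)=1$. Both are Whittaker functions, continuous up to $E>0$. The formula of Hostler and Pratt \cite{HP,H} is
\[
(H-E)^{-1}(x,y)=\frac{\tilde\phi(a)\phi'(b)-\tilde\phi'(a)\phi(b)}{4\pi d}.
\]
We also use the following standard facts; see \cite{DR} and \cite[Lemma 4.1]{GJZ}. One has $P_{\rm ac}(H)=\one_{(0,\infty)}(H)$. On $E>0$ the half-line operator has spectral measure $\gamma(E)\,dE$, where $\gamma(E)=(1-e^{-\pi/\sqrt E})^{-1}$; that is, $\Im\tilde\phi=\pi\gamma\phi$. The function
\[
u=\gamma^{1/2}\phi
\]
oscillates at infinity with amplitude $(\pi^2E)^{-1/4}$.

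By Stone's formula, the spectral density of $H$ is the continuous, positive semidefinite kernel
\begin{equation}\label{dens}
\cE(E;x,y)=\frac{u(a)u'(b)-u'(a)u(b)}{4\pi d}.
\end{equation}
In the sense of distributions in $(x,y)$,
\begin{equation}\label{Kdef}
K(t;x,y)=\lim_{\epsilon\downarrow0}\int_0^\infty e^{-itE}\chi(\epsilon E)\,\cE(E;x,y)\,dE .
\end{equation}

\subsection{WKB form of the spectral measure}
Extend $\gamma$ smoothly by $\gamma=1$ for $E\le0$. On the set $\rho>0$, $E\ge-\frac1{4(1+\rho)}$, define
\[
\xi=\Big(E+\frac1\rho\Big)^{1/2},\quad W(E,\rho)=\int_0^\rho\xi,\quad \zeta=\rho\xi,\quad P_\rho=\Big(E+\frac1{1+\rho}\Big)^{1/2}.
\]
We have $\frac13\le\rho\partial_\rho\log\zeta\le1$ and $P_\rho\le\xi$. If $\zeta\gtrsim1$, then $P_\rho\sim\xi$. If $\zeta\lesssim1$, then $\rho+|E|\rho^2\lesssim1$ and $P_\rho^2\sim1+|E|$.

Write $f\in\cS(\mu)$ if $|(\rho\partial_\rho)^j\partial_E^lf|\lesssim\mu P_\rho^{-2l}$ for all $j,l$. For example, $\xi^m\in\cS(\xi^m)$ and $W\in\cS(\zeta)$. The next lemma is a higher-order Liouville--Green approximation that is uniform across $E=0$.

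\begin{lemma}\label{wkb}
There are $A\in\cS(P_\rho^{-1/2})$ and $B\in\cS(P_\rho^{1/2})$ such that
\[
u=\Re(e^{iW}A),\qquad u'=\Re(e^{iW}B).
\]
If $E>0$ and $\zeta$ is large, then $|A|\sim P_\rho^{-1/2}$.
\end{lemma}

\begin{proof}
By its power series, $\phi/\rho$ is an entire function of $(\rho,E\rho^2)$. Also $|\partial_E^l\gamma^{1/2}|\lesssim(1+|E|)^{1/4-l}$. Hence
\begin{equation}\label{small}
u\in\cS(\rho P_\rho^{1/2}),\quad u'\in\cS(P_\rho^{1/2}),\quad e^{\pm iW}\in\cS(1)\qquad\text{where }\zeta\lesssim1,
\end{equation}
and there we may take $A=e^{-iW}u$ and $B=e^{-iW}u'$.

For $\zeta\ge C_0$, with $C_0$ large, define $\omega_0=\xi$ and
\[
\omega_{j+1}^2=\xi^2+\tfrac14\big((\log\omega_j)'\big)^2-\tfrac12(\log\omega_j)''\qquad(0\le j\le J).
\]
By induction, $\omega_{j+1}^2-\omega_j^2\in\cS(\rho^{-2}\zeta^{-2j})$ and $\log(\omega_{j+1}/\omega_j)\in\cS(\zeta^{-2j-2})$. Put $\omega=\omega_J$, $\varepsilon=\omega_J^2-\omega_{J+1}^2$, and
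\[
\Theta=W+\int_0^\rho\big(1-\chi(\zeta/C_0)\big)(\omega-\xi),\qquad h=\omega^{-1/2}e^{i\Theta}.
\]
Since $P_\rho$ decreases in $\rho$ and $\int_{\zeta\ge1}\zeta^{-1}d\rho/\rho\lesssim1$, we have $\Theta-W\in\cS(1)$.

For $\zeta\ge2C_0$ one has $h''+(\xi^2+\varepsilon)h=0$ and $\Im(\bar hh')=1$. Thus $c=i(u\bar h'-u'\bar h)$ satisfies $u=\Re(ch)$, $u'=\Re(ch')$, and
\[
\rho\,c'=-\frac{i\rho\varepsilon}{2\omega}\big(c+e^{-2i\Theta}\bar c\big).
\]
Here $\rho\varepsilon/\omega\in\cS(\zeta^{-2J-1})$, and each derivative of $e^{-2i\Theta}$ costs one extra factor $\zeta$. For large $J$, both coefficients therefore lie in $\cS(\zeta^{-1})$ up to the required order.

By \eqref{small}, $c\in\cS(1)$ where $\zeta\sim C_0$. Gronwall's inequality, applied outwards from $\zeta=2C_0$, and induction on $l$ give $|\partial_E^lc|\lesssim P_\rho^{-2l}$. The equation then gives $c\in\cS(1)$. Take $A=e^{-iW}ch$ and $B=e^{-iW}ch'$, and glue the two choices with $\chi(\zeta/2C_0)$. If $E>0$, then $|c|\to\pi^{-1/2}$ at infinity, so $|c|\sim1$ by Gronwall's inequality.
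\end{proof}

Put
\[
P=P_a,\quad M=(P_b/P_a)^{1/2},\quad W_\pm=W(E,a)\pm W(E,b),\quad D_+=L,\quad D_-=d .
\]
The function $1/\xi$ increases in $\rho$, and on $[a/2,a]$ it is comparable to its value at $a$. Hence, for $l\ge1$,
\begin{equation}\label{phase}
|\partial_E^lW_\pm|\sim D_\pm\,\xi(E,a)^{1-2l}\le D_\pm P^{1-2l}.
\end{equation}
The last two quantities are comparable when $PD_\pm\gtrsim1$.

Let $\beta=(1+b)^{-1/4}$ if $a\ge\max(1,2b)$, and $\beta=0$ otherwise. If $\beta=0$, then $M\sim1$. If $\beta\neq0$, then $D_\pm\sim L$, $P\gtrsim L^{-1/2}$ and $P_b^2\le P^2+\beta^4$. In all cases,
\begin{equation}\label{M}
M\lesssim1+\beta P^{-1/2}\lesssim(1+PD_\pm)^{1/2}.
\end{equation}

\begin{proposition}\label{struct}
For $E\ge0$ one has $\cE=\sum_\pm\Re(e^{iW_\pm}\alpha_\pm)$, where
\[
|\partial_E^l\alpha_\pm|\lesssim\frac{MP}{1+PD_\pm}\,P^{-2l}.
\]
When $Pd\ge16$,
\begin{equation}\label{alpha}
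\alpha_+=\frac{A(a)B(b)-B(a)A(b)}{8\pi d},\qquad
\alpha_-=\frac{A(a)\overline{B(b)}-B(a)\overline{A(b)}}{8\pi d}.
\end{equation}
\end{proposition}

\begin{proof}
Say that $f$ has size $\mu$ if $|\partial_E^lf|\lesssim\mu P^{-2l}$. The cutoffs $\chi(Pd)$ and $\chi(PL/8)$ have size $1$, so we may argue region by region. By \eqref{phase}, $e^{-iW_-}$ has size $1$ where $Pd\lesssim1$.

Let $PL\ge8$. By \eqref{dens} and Lemma \ref{wkb}, the representation holds with \eqref{alpha}, and both numerators have size $M$. The numerator of $\alpha_+$ vanishes at $a=b$, so it has size $d/L$ if $b\ge a/2$. If $b\le a/2$, then $d\sim L$. Thus $\alpha_+$ has size $M/L$, as required. The bound for $\alpha_-$ is clear if $Pd\ge1$.

If $PL\ge8$ and $Pd\le2$, then $b\ge a/2$. The function $d\,\Re(e^{iW_-}\alpha_-)$ vanishes at $a=b$, and its $a$-derivative has size $P$. So $\Re(e^{iW_-}\alpha_-)$ has size $P$, and we replace $\alpha_-$ by $e^{-iW_-}\Re(e^{iW_-}\alpha_-)$.

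Finally let $PL\le16$. Then \eqref{small} applies on $(0,a]$, and
\[
4\pi\cE=\frac1d\int_b^a\big(u'(\rho)u'(b)-u''(\rho)u(b)\big)\,d\rho
\]
has size $P$. Take $\alpha_+=0$ and $\alpha_-=e^{-iW_-}\cE$.
\end{proof}

\subsection{The density at zero energy}
Write $\cE_0(x,y)=\cE(0;x,y)$.

\begin{lemma}\label{zero}
\emph{(i)} $4\pi|\cE_0|\le1=4\pi\cE_0(0,0)$, and $\sup_{L\ge2}4\pi|\cE_0|<1$.

\emph{(ii)} $|\cE_0|\lesssim d^{-1}+L^{-3/4}(1+b)^{-1/4}$.

\emph{(iii)} For each coordinate octant $\Gamma$, the kernel $|\cE_0|$ maps $L^{6/5}(\Gamma)$ to $L^6(\Gamma)$. On $\R^3$, $\|\cE_0\|_{p'\to p}\lesssim1$ for $6\le p\le\infty$.
\end{lemma}

\begin{proof}
At $E=0$ we have $u=\sqrt\rho\,J_1(2\sqrt\rho)$ and $u'=J_0(2\sqrt\rho)$. So $4\pi\cE_0(x,x)=(J_0^2+J_1^2)(2\sqrt r)$. Since $(J_0^2+J_1^2)'(z)=-2J_1(z)^2/z$, this decreases strictly from $1$, and (i) follows from the Cauchy--Schwarz inequality. Part (ii) follows from $|\cE_0|\lesssim M/d$ and \eqref{M}.

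For $x,y\in\Gamma$ we have $x\cdot y\ge0$, hence $b\ge\min(r,s)/4$, and
\[
|\cE_0|\lesssim d^{-1}+\max(r,s)^{-3/4}\min(r,s)^{-1/4}.
\]
The first kernel is bounded from $L^{6/5}$ to $L^6$ by the Hardy--Littlewood--Sobolev inequality. Between dyadic shells of radii $R'\le R$, the second has norm $O((R'/R)^{1/4})$ by H\"older's inequality, so it is bounded too. By positivity, $\langle\cE_0f,f\rangle\le8\sum_\Gamma\langle\cE_0\one_\Gamma f,\one_\Gamma f\rangle$. This gives $p=6$, and we interpolate with (i).
\end{proof}

\section{Dispersive estimates for the propagator}

\subsection{Pointwise asymptotics}
\begin{proposition}\label{point}
There is $c_0>0$ such that, for all $t>0$,
\[
\Big|K(t;x,y)-\frac{\cE_0(x,y)}{it}\Big|\lesssim t^{-3/2}+\one_{\{L\ge c_0t^{2/3}\}}\,t^{-1}L^{-1/2}(1+b)^{-1/4}.
\]
In particular, the left side is $O(t^{-3/2}+t^{-4/3})$.
\end{proposition}

\begin{proof}
Insert Proposition \ref{struct} into \eqref{Kdef}. The factor $\chi(\epsilon E)$ preserves the amplitude bounds uniformly, and the dyadic sums below converge absolutely, so we omit it. We obtain four integrals $I=\int_0^\infty e^{i\Phi}\alpha\,dE$, in which $\Phi+tE$ is one of $\pm W_+$, $\pm W_-$. Let $D$ be the corresponding $D_\pm$, and put $I^0=e^{i\Phi(0)}\alpha(0)/(it)$. The four terms $I^0$ add up to $\cE_0/(it)$.

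Let $Q_0$ be the value of $P$ at $E=0$. Split $I=\sum I_Q$ over $Q=2^jQ_0$, using $\chi(P/Q_0)$ for $j=0$ and $\psi(P/Q)$ for $j\ge1$. On the support of $I_Q$ we have $P\sim Q$, $E\lesssim Q^2$ and, by \eqref{M}, $|\partial_E^l\alpha|\lesssim Q^{1-2l}$. Fix a large constant $C_1$.

\emph{High frequencies, $Q>C_1D/t$.} By \eqref{phase}, $|\Phi'|\sim t$ and $|\Phi^{(l)}|\lesssim tQ^{2-2l}$. If $Q\ne Q_0$, two integrations by parts give
\begin{equation}\label{high}
|I_Q|\lesssim Q^3(1+tQ^2)^{-2},
\end{equation}
and these bounds sum to $O(t^{-3/2})$.

Suppose that $Q=Q_0$ is a high frequency. If $tQ^2\le1$, then $|I_Q|+|I^0|\lesssim Q^3+Q/t\lesssim t^{-3/2}$. If $tQ^2\ge1$, the same integrations by parts give
\[
I_Q=-\frac{e^{i\Phi(0)}\alpha(0)}{i\Phi'(0)}+O\Big(\frac1{Qt^2}\Big)=I^0+O\Big(\frac M{Qt^2}\Big),
\]
because $\Phi'(0)=-t+O(D/Q)$ and $|\alpha|\lesssim M/D$. If $\beta=0$, the error is $O(t^{-3/2})$. If $\beta\ne0$, then $Q\sim L^{-1/2}$ and $t\gtrsim L^{3/2}$, so the error is $O(L^{3/4}t^{-2})=O(t^{-3/2})$.

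\emph{Low frequencies, $Q\le C_1D/t$.} Here
\[
|I_Q|\lesssim(1+\beta Q^{-1/2})(Q/D)^{3/2}.
\]
For $QD\le1$ this follows from $|I_Q|\lesssim Q^3$. For $QD\ge1$ it is van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St}, since $|\Phi''|\sim DQ^{-3}$. The sum over low frequencies is $O(t^{-3/2}+\beta t^{-1}L^{-1/2})$. If $Q_0$ is low, then $|I^0|\lesssim Mt^{-1}(Q_0/D)^{1/2}$ obeys the same bound. Finally, when $\beta\ne0$, low frequencies exist only if $L^{-1/2}\lesssim L/t$, that is, $L\gtrsim t^{2/3}$.
\end{proof}

\subsection{Operator bounds near the focal axis}
The focal axis is $\{b=0\}$. We measure the distance to it by
\[
w=\lambda\vartheta,\qquad \lambda=\sqrt{rs/L},\qquad \vartheta=|\hat x+\hat y| .
\]
Thus $w^2=4ab/L\sim b$. In this subsection and the next, $t$ is large and
\[
\tfrac14c_0t^{2/3}\le\Lambda\le t^{5/6},\qquad N=t^{5/6}/\Lambda,\qquad \nu=\Lambda/t .
\]
We work where $L\sim\Lambda$ and $w\lesssim N$. The parameters satisfy
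\begin{equation}\label{par}
\Lambda^{-1/2}\lesssim\nu\ll1,\qquad N^2\nu\lesssim1,\qquad Nt\ll\Lambda^2,\qquad N\sqrt t\lesssim\Lambda .
\end{equation}
The first lemma uses the classical device of freezing one variable, as in the proof of Stein's oscillatory integral theorem in \cite[\S2.2]{So}.

\begin{lemma}\label{ang}
Suppose that $\sigma(r,s,w)$ vanishes for $w>n(r,s)$ and that $|(w\partial_w)^j\sigma|\le m(r,s)w^{-1/2}$ for $j\le2$. Then
\[
\|e^{\pm iw}\sigma\|_{2\to2}\lesssim\|nmL\|_{L^2(ds)\to L^2(dr)},\qquad
\|e^{\pm iw}\sigma\|_{6/5\to6}\lesssim\|mL^{1/3}\|_{L^{6/5}(ds)\to L^6(dr)} .
\]
\end{lemma}

\begin{proof}
Passing to the measures $ds$ and $dr$ multiplies a kernel by $(rs)^{2/p}=\lambda^{4/p}L^{2/p}$. By Minkowski's inequality it is enough to fix $r,s$, take $m=1$, and bound the resulting operator on $\mathbb S^2$ by $n\lambda^{-2}$ for $p=2$ and by $\lambda^{-2/3}$ for $p=6$.

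Given an equator, let $(v,\varphi)$ and $(v',\varphi')$ be the latitude and longitude of $\hat x$ and $-\hat y$. With $\delta=2|\sin\frac{\varphi-\varphi'}2|$,
\begin{equation}\label{chord}
\vartheta^2=4\sin^2\tfrac{v-v'}2+\delta^2\cos v\cos v' .
\end{equation}
For a small fixed $\epsilon$, on the set $|v|,|v'|<\epsilon$, $|v-v'|<\epsilon\delta$, this gives
\begin{equation}\label{geo}
\vartheta\sim\delta,\qquad-\partial_v\partial_{v'}\vartheta\sim\delta^{-1},\qquad|\partial_v^i\partial_{v'}^j\vartheta|\lesssim\delta^{1-i-j}.
\end{equation}
Any two distinct points lie on a great circle. For every equator whose pole is within $\epsilon/10$ of a pole of that circle, the function $\chi(3v/\epsilon)\chi(3v'/\epsilon)\chi(3(v-v')/\epsilon\delta)$ equals $1$ at the pair. A finite net of poles therefore yields a partition of unity on $\{\vartheta>0\}$, subordinate to sets of the above form, whose derivatives of order $j$ are $O(\vartheta^{-j})$. We insert one of its members.

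Fix $\varphi,\varphi'$, and let $T_\delta$ be the remaining operator from $v'$ to $v$. It vanishes unless $\delta\lesssim n/\lambda$. The kernel of $T_\delta T_\delta^*$ is an integral in $v'$ over an interval of length $O(\delta)$, with amplitude $O((\lambda\delta)^{-1})$ and phase $\pm\lambda(\vartheta(v,v')-\vartheta(\tilde v,v'))$. By \eqref{geo}, the derivative $\delta\partial_{v'}$ of this phase has modulus comparable to $\lambda|v-\tilde v|$, and the higher ones are $O(\lambda|v-\tilde v|)$. Integration by parts bounds the kernel by $C\lambda^{-1}(1+\lambda|v-\tilde v|)^{-2}$. Hence
\begin{equation}\label{slice}
\|T_\delta\|_{2\to2}\lesssim\lambda^{-1},\qquad\|T_\delta\|_{1\to\infty}\lesssim(\lambda\delta)^{-1/2}.
\end{equation}
Integrating the first bound over $\delta\lesssim n/\lambda$ gives the case $p=2$. Interpolation gives $\|T_\delta\|_{6/5\to6}\lesssim\lambda^{-2/3}\delta^{-1/3}$, and the Hardy--Littlewood--Sobolev inequality in $\varphi$ gives the case $p=6$.
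\end{proof}

We next exploit the radial oscillation. Put
\[
\mathcal N_2=N(t\Lambda^2)^{1/2},\qquad\mathcal N_6=(t\Lambda^2)^{1/6}.
\]
Call $\sigma(r,s,w)$ \emph{admissible} if it is supported in $L\sim\Lambda$, $w\lesssim N$, and all its derivatives with respect to $r\partial_r$, $s\partial_s$, $w\partial_w$ are $O(w^{-1/2})$.

\begin{lemma}\label{rad}
Let $\sigma$ be admissible, let $L_0\in\R$, and let $S:\R\to\R$ satisfy
\begin{equation}\label{S}
S''\sim t^{-1},\qquad|S^{(j)}|\lesssim t^{-1}\Lambda^{2-j}\quad(j\ge2).
\end{equation}
Then $\|\one_{\{L>L_0\}}e^{i(S(L)\pm w)}\sigma\|_{p'\to p}\lesssim\mathcal N_p$ for $p=2,6$.
\end{lemma}

\begin{proof}
After a partition of unity in $s/r$ and a transposition, we may assume $r\sim\Lambda$. Steps 1 and 2 bound the operator $T$ with kernel $e^{i(S(L)\pm w)}\sigma$. The part $s\lesssim t/\Lambda$ has norm $O(\mathcal N_p)$ by Lemma \ref{ang} and H\"older's inequality. Split the rest into pieces $T_R$ by means of $\psi(s/R)$, where $R=2^jt/\Lambda\lesssim\Lambda$ and $j\ge0$.

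\emph{Step 1: one piece.} Here $\lambda\sim\sqrt R$. Localize in angle and fix $\varphi,\varphi'$ as in Lemma \ref{ang}. Now $T_\delta$ acts from $(s,v')$ to $(r,v)$, with Lebesgue measure. The phase of $T_\delta T_\delta^*$ is
\[
\big[S(r+s)-S(\tilde r+s)\big]\pm\lambda(r,s)\big[\vartheta(v,v')-\vartheta(\tilde v,v')\big]\pm\big[\lambda(r,s)-\lambda(\tilde r,s)\big]\vartheta(\tilde v,v').
\]
Put $X_1=R|r-\tilde r|/t$ and $X_2=\sqrt R\,|v-\tilde v|$, and consider derivatives of positive order with respect to $R\partial_s$ and $\delta\partial_{v'}$.
\begin{itemize}
\item The first term does not depend on $v'$. Its derivatives are $O(X_1)$, and its first $s$-derivative has modulus $\sim X_1$.
\item The derivatives of the second term are $O(X_2)$, and its first $v'$-derivative has modulus $\sim X_2$.
\item Since $\partial_r\lambda=\lambda s/(2rL)$, the derivatives of the third term are $O(X_1Nt/\Lambda^2)$. By \eqref{par}, this is much smaller than $X_1$.
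\end{itemize}
The gradient therefore has length $\sim X_1+X_2$, and the kernel of $T_\delta T_\delta^*$ is $O(\sqrt R\,(1+X_1+X_2)^{-3})$. Schur's test gives $\|T_\delta\|_{2\to2}\lesssim(t/R)^{1/2}$. So \eqref{slice} holds with $\lambda=\sqrt R$ and an extra factor $t^{1/2}$ in the first bound. Finishing as before and restoring the weight $(\Lambda R)^{2/p}$, we get $\|T_R\|_{p'\to p}\lesssim\mathcal N_p$.

\emph{Step 2: summation.} Let $g_R[\sigma]=e^{-iS(r)}T_Rf$, where $T_R$ is formed with the amplitude $\sigma$. With $R=2^jt/\Lambda$, and with $\partial_r$ taken at fixed $s$ and fixed angles,
\[
\Lambda\partial_r\big(S(r+s)-S(r)\pm w\big)=2^jq,\qquad q=\frac tR\Big(\int_0^sS''(r+\tau)\,d\tau\pm\frac{ws}{2rL}\Big).
\]
By \eqref{S} and \eqref{par}, $q\sim1$ for $s\sim R$, and there multiplication by $q^{\pm1}$ preserves admissibility. With $\tilde\sigma=\sigma/(iq)$,
\[
\Lambda\partial_rg_R[\sigma]=2^jg_R[iq\sigma+2^{-j}\Lambda\partial_r\sigma],\qquad
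g_R[\sigma]=2^{-j}\big(\Lambda\partial_rg_R[\tilde\sigma]-g_R[\Lambda\partial_r\tilde\sigma]\big).
\]
Let $\Delta_k$, $k\ge0$, be the inhomogeneous Littlewood--Paley projections in the variable $r/\Lambda\in\R$, and use the measure $\Lambda^2dr\,d\hat x$. The two identities and Step 1 give
\[
\|\Delta_kg_R\|_p\lesssim2^{-|j-k|}\mathcal N_p\|\one_{s\sim R}f\|_{p'} .
\]
Since $p'\le2\le p<\infty$, the Littlewood--Paley inequality yields
\[
\Big\|\sum_Rg_R\Big\|_p\lesssim\mathcal N_p\Big(\sum_R\|\one_{s\sim R}f\|_{p'}^2\Big)^{1/2}\lesssim\mathcal N_p\|f\|_{p'} .
\]

\emph{Step 3: the sharp cutoff.} The operator
\[
\Pi g(r)=\frac{g(r)}2+\frac1{2\pi i}\,\mathrm{p.v.}\!\int e^{-i\tau\sqrt tS'(L_0)}g(r+\tau\sqrt t)\,\chi(\tau)\frac{d\tau}\tau
\]
is uniformly bounded on $L^p(dr)$, as the Hilbert transform is. It preserves the localization $r\sim\Lambda$, so $\|\Pi T\|_{p'\to p}\lesssim\mathcal N_p$. Put $X=\sqrt t\,(S'(L)-S'(L_0))$, which is comparable to $(L-L_0)/\sqrt t$. The kernel of $\Pi T$ is $e^{i(S(L)\pm w)}G(X)$, where
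\begin{gather*}
G(X)=\frac\sigma2+\frac1{2\pi i}\,\mathrm{p.v.}\!\int e^{i\tau X}\sigma_\tau\,\chi(\tau)\frac{d\tau}\tau,\\
\sigma_\tau=e^{i(S(L+\tau\sqrt t)-S(L)-\tau\sqrt tS'(L))}e^{\pm i(\theta-1)w}\sigma(r+\tau\sqrt t,s,\theta w),\qquad\theta=\frac{\lambda(r+\tau\sqrt t,s)}{\lambda(r,s)} .
\end{gather*}
The function $\theta-1$ and its $\tau$-derivatives are $O(\sqrt t/\Lambda)$. By \eqref{S} and \eqref{par}, it follows that $\partial_\tau^i(w\partial_w)^j\sigma_\tau=O(w^{-1/2})$. Thus $G'(X)=O(\langle X\rangle^{-3}w^{-1/2})$, while $G(-\infty)=0$ and $G(+\infty)=\sigma$. The same argument applies to $w$-derivatives, so
\[
|(w\partial_w)^j(G-\one_{\{L>L_0\}}\sigma)|\lesssim\langle(L-L_0)/\sqrt t\rangle^{-2}w^{-1/2}.
\]
By Young's inequality, a kernel $k(r+s)$ maps $L^{p'}(ds)$ to $L^p(dr)$ with norm at most $\|k\|_{L^{p/2}}$. Lemma \ref{ang} therefore bounds this difference by $C\mathcal N_p$.
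\end{proof}

\subsection{The kernel near the focal axis}
From now on $L_0=(3t)^{2/3}$ and $Y=(L-L_0)/\sqrt t$.

\begin{lemma}\label{axis}
For $\Lambda/2\le L\le2\Lambda$ and $w\le2N$,
\[
K=t^{-1}\Lambda^{-1/2}\sum_\pm e^{\pm iw}\Big(\one_{\{L>L_0\}}e^{iS(L)}\sigma_\pm(L,w)+\varrho_\pm(L,w)\Big)+O(t^{-3/2}).
\]
Here $S$ satisfies \eqref{S}, and
\[
|(L\partial_L)^i(w\partial_w)^j\sigma_\pm|\lesssim w^{-1/2},\qquad|(w\partial_w)^j\varrho_\pm|\lesssim\langle Y\rangle^{-1}w^{-1/2}.
\]
\end{lemma}

\begin{proof}
In this region $b\nu\lesssim1$, $d\sim L$ and $Pd\gg1$, so \eqref{alpha} applies. For a large constant $C_2$, and with $\xi=\xi(E,L)$, put
\[
\eta(E,L)=\chi(\xi/C_2\nu)\big(1-\chi(C_2\xi/\nu)\big)\eta_0(EL),
\]
where $\eta_0$ is smooth, equals $1$ on $[0,\infty)$ and vanishes on $(-\infty,-\frac18]$.

Consider the integrals in the proof of Proposition \ref{point} that have phases $-W_\pm$, and those that have phases $+W_\pm$ and an extra factor $1-\eta$. On their dyadic pieces $|\Phi'|\gtrsim t+L/Q$. The pieces with $Q\gg\nu$ satisfy \eqref{high}, since $Q_0\lesssim\nu$. Those with $Q\lesssim\nu$ are $O(MQ/L^2)=O((Q/L)^{3/2})$, by the first-derivative test and \eqref{M}. Hence
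\begin{equation}\label{out}
K=\frac12\sum_\pm\int_0^\infty e^{-itE+iW_\pm}\alpha_\pm\eta\,dE+O(t^{-3/2}).
\end{equation}

Regard $b=\frac12(L-\sqrt{L^2-Lw^2})$ and $a=L-b$ as functions of $(L,w)$, and use the derivatives $\nu^2\partial_E$, $L\partial_L$, $w\partial_w$. On the support of $\eta$ we have $P_a\sim\nu$, $|E|\lesssim\nu^2$ and $P_b\sim\langle w\rangle^{-1}$. So $\alpha_\pm\eta$ and all its derivatives are $O(\Lambda^{-1}\nu^{-1/2}w^{-1/2})$. Next,
\[
W_\pm-W(E,L)\mp w=-\int_a^L\xi\,d\rho\pm\int_0^b\frac{E\,d\rho}{\xi+\rho^{-1/2}}\pm2\sqrt b\,\big(1-\sqrt{1-b/L}\big).
\]
The three terms and their derivatives are $O(b\nu)$, $O(\nu^2b^{3/2})$ and $O(b^{3/2}/L)$ respectively. All of these are $O(b\nu)=O(1)$. Each term of \eqref{out} is therefore of the form
\begin{equation}\label{model}
e^{\pm iw}\Lambda^{-1}\nu^{-1/2}\int_0^\infty e^{i\Psi(E,L)}g_\pm(E,L,w)\,dE,\qquad\Psi=W(E,L)-tE,
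\end{equation}
where $g_\pm$ is supported in $\operatorname{supp}\eta$ and has all derivatives $O(w^{-1/2})$.

The function $\Psi_E$ decreases strictly in $E$ and tends to $-t$, and
\[
\Psi_E(0,L)=\tfrac13(L^{3/2}-L_0^{3/2}).
\]
Also, $L^{-3/2}W_E$ depends only on $EL$. So there is $\epsilon_0>0$ such that, for $L\ge(1-2\epsilon_0)L_0$, the phase has exactly one critical point $E_c>-1/(8L)$. It is positive exactly when $L>L_0$, and $\xi_c:=\xi(E_c,L)\sim L/t$. Put $S(L)=\Psi(E_c,L)$. Since $L\xi_c^2\ge\frac78$,
\[
S''=\Psi_{LL}-\frac{\Psi_{LE}^2}{\Psi_{EE}}=\Big(\xi_c^2\int_0^L\xi^{-3}d\rho\Big)^{-1}-\frac1{2L^2\xi_c}\ge\frac{\xi_c}{3L}\gtrsim\frac1t .
\]
In the variables $E/\nu^2$ and $L/\Lambda$, the function $\Psi/(\Lambda\nu)$ has bounded derivatives, and its second derivative in the first variable is $\sim-1$. This gives the remaining bounds in \eqref{S}.

By stationary phase with the large parameter $\Lambda\nu$, the expression \eqref{model} with $\int_0^\infty$ replaced by $\int_\R$ equals $t^{-1}\Lambda^{-1/2}e^{i(S\pm w)}\sigma_\pm$, with $\sigma_\pm$ as stated. We cut $\sigma_\pm$ off smoothly between $(1-\epsilon_0)L_0$ and $L_0$. We extend $S$ to $\R$ by gluing $S''$ to the constant $1/t$.

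What remains is $\int_0^\infty-\one_{\{L>L_0\}}\int_\R$. Up to sign, this is an integral over a half-line on which
\[
|\Psi_E|\ge|\Psi_E(0,L)|\sim\Lambda^{1/2}|L-L_0|\gtrsim(\Lambda\nu^{-3})^{1/2}|Y| .
\]
Since $|\Psi_{EE}|\sim\Lambda\nu^{-3}$, the first- and second-derivative tests give the bound on $\varrho_\pm$.
\end{proof}

\subsection{The upper bounds in Theorem \ref{main}}
\begin{proposition}\label{six}
For large $t$, $\|K(t)\|_{6/5\to6}\lesssim t^{-17/18}$.
\end{proposition}

\begin{proof}
It suffices to write $K=K'+K''$ with
\begin{equation}\label{goal}
\|K'\|_{2\to2}\lesssim1,\qquad\|K'\|_{6/5\to6}\lesssim t^{-17/18},\qquad|K''|\lesssim t^{-17/12}.
\end{equation}
Indeed, $\|K\|_{2\to2}\le1$ then gives $\|K''\|_{2\to2}\lesssim1$, and interpolation gives $\|K''\|_{6/5\to6}\lesssim t^{-17/18}$.

Let $\Lambda$ run over the dyadic numbers in $[\frac14c_0t^{2/3},t^{5/6}]$, and decompose
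\[
K=\chi(d/t^{5/9})K+\sum_\Lambda\psi(L/\Lambda)\chi(w/N)K+K_{\rm rest}.
\]
The first term and the sum have disjoint supports. On the support of $K_{\rm rest}$ we have $L\ge d\ge t^{5/9}$, and either $L<c_0t^{2/3}$ or $L\langle w\rangle\gtrsim t^{5/6}$. Proposition \ref{point} and Lemma \ref{zero}(ii) give $|K_{\rm rest}|\lesssim t^{-17/12}$, so this term goes into $K''$.

By Fourier inversion, multiplying a kernel by $\chi(d/R)$ averages its conjugates by the modulations $e^{ix\cdot k}$. This increases $L^{p'}\to L^p$ norms by at most a constant independent of $R$. In particular, the first term is bounded on $L^2$. On its support, $L\ge c_0t^{2/3}$ implies $b\sim L$, so $K=\cE_0/(it)+O(t^{-3/2})$ there. By Lemma \ref{zero}(iii) and Young's inequality, its $L^{6/5}\to L^6$ norm is $O(t^{-1}+t^{-3/2+5/9})=O(t^{-17/18})$. It goes into $K'$.

To each term of the sum we apply Lemma \ref{axis}, and we replace $\varrho_\pm$ by $\chi(w\langle Y\rangle/N)\varrho_\pm$. The errors are $O(t^{-3/2}+t^{-1}(\Lambda N)^{-1/2})=O(t^{-17/12})$, and their supports have bounded overlap, so they go into $K''$.

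The terms with $\sigma_\pm$ have norm $O(t^{-1}\Lambda^{-1/2}\mathcal N_p)$ by Lemma \ref{rad}. So do the truncated terms with $\varrho_\pm$, by Young's inequality and Lemma \ref{ang} with $m\sim\langle Y\rangle^{-1}\one_{L\sim\Lambda}$ and $n=2N\langle Y\rangle^{-1}$. This bound equals $t^{1/3}\Lambda^{-1/2}$ for $p=2$ and $t^{-5/6}\Lambda^{-1/6}$ for $p=6$. Summing over $\Lambda\gtrsim t^{2/3}$ gives \eqref{goal}.
\end{proof}

For bounded $t$, Proposition \ref{point} gives $|K|\lesssim t^{-3/2}$, and the upper bound in \eqref{law} follows by interpolation with $L^2$. Let $t$ be large. For $2\le p\le6$, interpolate Proposition \ref{six} with $L^2$. The kernel $K-\cE_0/(it)$ has norm $O(t^{-17/18})$ at $p=6$ and $O(t^{-4/3})$ at $p=\infty$. With Lemma \ref{zero}(iii), this gives
\[
\|K(t)\|_{p'\to p}\lesssim t^{-\frac43+\frac7{3p}}+t^{-1}\qquad(6\le p\le\infty).
\]

We turn to the upper bound in \eqref{const}. If $L\le2$, the indicator in Proposition \ref{point} vanishes unless $t\lesssim1$, in which case $t^{-4/3}\lesssim t^{-3/2}$. So for all $t>0$,
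\begin{equation}\label{near}
K=\frac{\cE_0}{it}+O(t^{-3/2})\qquad(L\le2).
\end{equation}
If $L\ge2$, Lemma \ref{zero}(i) gives $|K|\le\frac{1-c}{4\pi t}+C(t^{-4/3}+t^{-3/2})$ with $c>0$. By Young's inequality, $Ct^{-4/3}\le\frac c{4\pi t}+C't^{-3/2}$. In both cases $|K|\le\frac1{4\pi t}+O(t^{-3/2})$.

\section{Lower bounds and sharpness}

\begin{proposition}\label{low1}
Let $2\le p\le\infty$. Then $\|K(t)\|_{p'\to p}\gtrsim t^{-3(1/2-1/p)}$ for all $t>0$, and $\|K(t)\|_{p'\to p}\gtrsim t^{-1}$ for large $t$. Moreover, $\|K(t)\|_{1\to\infty}\ge\frac1{4\pi t}-Ct^{-3/2}$.
\end{proposition}

\begin{proof}
As $|x_0|\to\infty$, the translates $-\Delta-|x-x_0|^{-1}$ converge to $-\Delta$ on the common core $C_c^\infty$, hence in the strong resolvent sense. The function $e^{-itE}\one_{E>0}$ is continuous except at $0$, which is not an eigenvalue of $-\Delta$. So the translates of $U(t)$ converge strongly to $e^{it\Delta}$, and $\|U(t)\|_{p'\to p}\ge\|e^{it\Delta}\|_{p'\to p}$.

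The other two claims follow by testing \eqref{near} on small balls about the origin, since $\cE_0$ is continuous and $\cE_0(0,0)=\frac1{4\pi}$.
\end{proof}

The two remaining examples are modelled on the point-concentration and Knapp examples for spectral clusters \cite[\S5.1]{So}.

\begin{proposition}\label{low2}
For $2\le p\le\infty$ and large $t$,
\[
\|K(t)\|_{p'\to p}\gtrsim t^{-\frac43+\frac7{3p}}+t^{-\frac{17}{12}(1-\frac2p)} .
\]
\end{proposition}

\begin{proof}
Take $\Lambda=2L_0$, so that $\nu\sim t^{-1/3}$ and $N\sim t^{1/6}$. Let $2L_0\le L\le3L_0$ and $w\le N$. By \eqref{alpha}, on the support of $\eta$,
\begin{align*}
\frac12\sum_\pm e^{iW_\pm}\alpha_\pm&=\frac{e^{iW(E,a)}}{8\pi d}\big(A(a)u'(b)-B(a)u(b)\big)\\
&=\frac{e^{iW(E,L)}}{8\pi L}\Big(A(L)J_0(w)+O\big(\nu^{1/2}\langle w\rangle^{3/2}\big)\Big),
\end{align*}
and $\nu^2\partial_E$ of the error obeys the same bound. The second line follows from Lemma \ref{wkb}, the identity $u'(0,b)=J_0(2\sqrt b)$, and the estimates
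\begin{gather*}
W(E,L)-W(E,a)=O(b\nu),\qquad b/L=O(b\nu),\qquad2\sqrt b-w=O(b\nu),\\
u(b)=O(\langle w\rangle^{1/2}),\qquad u'(b)=O(\langle w\rangle^{-1/2}),\qquad\partial_Eu'(b)=O(\langle w\rangle^{5/2}).
\end{gather*}
Insert this into \eqref{out}. We bound the error by van der Corput's lemma, and treat the main term as in Lemma \ref{axis}. Now $Y\sim t^{1/6}$, $E_c>0$, $\eta(E_c,L)=1$ and $|A(E_c,L)|\sim\nu^{-1/2}$. The result is
\[
K=e^{iS(L)}F(L)\Big(J_0(w)+O\big(t^{-1/3}\langle w\rangle^{3/2}+t^{-1/6}\big)\Big),\qquad|F|\sim t^{-4/3},\quad|F'|\lesssim t^{-2}.
\]

Fix a small $\epsilon>0$, and then let $t$ be large. Put $\lambda_0=\sqrt{L_0/2}\sim t^{1/3}$, $z=\lambda_0\vartheta$ and $n=\epsilon t^{1/6}$. Restrict $r$ and $s$ to $[L_0,L_0+\epsilon\sqrt t]$, and suppose $z\le4n$. Then $w=z+O(\epsilon^2)$, and $S(r+s)$ is affine up to $O(\epsilon^2)$. Hence
\[
K=c_t\,e^{i(r+s)S'(2L_0)}\big(J_0(z)+O(\epsilon^2\langle z\rangle^{-1/2})\big),\qquad|c_t|\sim t^{-4/3}.
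\]
We test $K$ on unimodular functions $f,g$, supported on sets of equal volume $V$, whose radial phases cancel the exponential. A bound $|\langle Kf,g\rangle|\gtrsim\mu V^2$ then implies $\|K\|_{p'\to p}\gtrsim\mu V^{2/p}$.

First let $\hat x$ and $-\hat y$ range over one cap of radius $\epsilon/\lambda_0$. Then $J_0(z)\ge\frac12$, so $\mu\sim t^{-4/3}$, while $V\sim L_0^2\sqrt t\,\lambda_0^{-2}\sim t^{7/6}$. This is the first bound.

Next, in the coordinates of \eqref{chord}, let
\[
|v|,|v'|\le\epsilon\sqrt n/\lambda_0,\qquad 2n\le\lambda_0\varphi\le3n,\qquad0\le\lambda_0\varphi'\le n .
\]
With $z'=\lambda_0(\varphi-\varphi')\in[n,3n]$, formula \eqref{chord} gives $z=z'+O(\epsilon^2)$. Therefore
\[
J_0(z)=(2\pi z')^{-1/2}\big(e^{i(z'-\pi/4)}+e^{-i(z'-\pi/4)}+O(\epsilon^2)\big).
\]
Choose the angular phases of $f$ and $g$ to cancel $e^{iz'}$. After an integration by parts in $\varphi$, the second exponential contributes a relative error $O(1/n)$. Thus $\mu\sim t^{-4/3}n^{-1/2}\sim t^{-17/12}$ and $V\sim t^{7/6}n^{3/2}\sim t^{17/12}$. This is the second bound.
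\end{proof}

Propositions \ref{low1} and \ref{low2} match the upper bounds of Section 3, and Theorem \ref{main} is proved.

\section{Global Strichartz estimates}

\subsection{Local smoothing}
Bounds of the following type are known for bounded attractive potentials \cite{Sk,IT}. We give a proof for the Coulomb potential, using the multiplier $1/\xi$ that appears in \cite{IT}.

\begin{lemma}\label{smooth}
For $E\ge0$ and $R\ge1$, $\|\one_{|x|\le R}\,\cE(E)\,\one_{|x|\le R}\|_{2\to2}\lesssim R^{3/2}$. Consequently,
\[
\|\one_{|x|\le R}U(t)f\|_{L^2(\R\times\R^3)}^2\lesssim R^{3/2}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
The second claim follows from the first by $TT^*$ and Plancherel's theorem in $t$. For the first, we may assume $E>0$ by continuity. By positivity, $\|\one_\Omega\cE\one_\Omega\|_{2\to2}$ is subadditive in $\Omega$. On a fixed ball, $|\cE|\lesssim1/d$ by Proposition \ref{struct}. It remains to treat a shell $R\le|x|\le2R$ with $R$ large.

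In angular momentum $\ell$, $\cE(E)$ is the rank-one operator $v\otimes v$ on $L^2(dr)$ \cite{DR}. Here $v$ is the regular solution of $v''+(\xi^2-m/r^2)v=0$, $m=\ell(\ell+1)$, with amplitude $(\pi^2E)^{-1/4}$ at infinity. Let $g=1/\xi$ and
\[
\mathcal V=g\big(v'^2+(\xi^2-m/r^2)v^2\big)-g'vv'+\tfrac12g''v^2 .
\]
The function $g'=\frac12r^{-1/2}(1+Er)^{-3/2}$ is convex, and $rg'\le g/2$. Hence
\[
\mathcal V'=\big(2m(g-rg')r^{-3}+\tfrac12g'''\big)v^2\ge mgv^2r^{-3}.
\]
Since $\mathcal V(0)=0$ and $\mathcal V(\infty)=1/\pi$, both $\mathcal V$ and $\int_0^\infty mgv^2r^{-3}dr$ are at most $1/\pi$. For large $r$ we have $r\xi\ge\sqrt r\gg1$, and so $\frac12\xi v^2\le\mathcal V+mgv^2r^{-2}$. Integrate this against $dr/r$ over $[R,2R]$. As $\xi\ge r^{-1/2}$, we obtain $\int_R^{2R}v^2dr\lesssim R^{3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{stri}}
By interpolation with the $L^\infty L^2$ bound, we need only treat $(q,p)=(2,6)$. It suffices to estimate $\one_\Gamma U(t)$ for each octant $\Gamma$. Localizing before the $TT^*$ argument, so as to separate conjugate points, is an idea used by Hassell and Zhang \cite{HZ}. We must show, for test functions $F,G$ on $\R\times\Gamma$, that
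\begin{equation}\label{bil}
\Big|\iint\langle K(t-t')F(t'),G(t)\rangle\,dt'\,dt\Big|\lesssim\|F\|_{L^2L^{6/5}}\|G\|_{L^2L^{6/5}} .
\end{equation}
Split $K=K^\sharp+K^\flat$, where $K^\sharp(t)=\chi(d/\sqrt{|t|})\,\cE_0/(it)$.

\emph{The threshold part.} For fixed $d$, the function $\chi(d/\sqrt{|t|})$ is an average of functions $\one_{|t|>\tau}$. Hence
\[
\Big|\int K^\sharp(t-t';x,y)F(t',y)\,dt'\Big|\lesssim|\cE_0(x,y)|\,\mathcal H^*F(t,y),
\]
where $\mathcal H^*$ is the maximal truncated Hilbert transform in $t$. This operator is bounded on $L^2_tL^{6/5}_y$, by Cotlar's inequality and the vector-valued bounds for the Hilbert transform and the maximal function \cite[Chs.~I--II]{St}. By Lemma \ref{zero}(iii), \eqref{bil} holds for $K^\sharp$.

\emph{The remainder.} For dyadic $T$, let $B_T$, $B_T^\sharp$, $B_T^\flat$ be the forms in \eqref{bil} with kernels $K$, $K^\sharp$, $K^\flat$, restricted to $T\le|t-t'|<2T$. Put $m_T(x)=1+T^{1/6}(1+|x|)^{-1/4}$. Say that such a family of forms has \emph{type} $(p_1,p_2;\theta)$ if it is bounded by
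\[
C\,T^{\frac3{2p_1}+\frac3{2p_2}-\frac12}\,\|m_T^\theta F\|_{L^2L^{p_1'}}\|m_T^\theta G\|_{L^2L^{p_2'}} .
\]
To check a type, one may assume that $F$ and $G$ are supported in a time interval $I$ of length $O(T)$.

(a) \emph{$B^\flat$ has type $(\infty,\infty;1)$.} On $\Gamma\times\Gamma$ we have $b\ge\min(r,s)/4$. For $|t|\sim T$, Proposition \ref{point} therefore bounds $K-\cE_0/(it)$ by $CT^{-3/2}m_T(x)m_T(y)$. Where $d\ge\sqrt{|t|}$, the same bound holds for $\cE_0/t$, by Lemma \ref{zero}(i) if $T\le1$ and by Lemma \ref{zero}(ii) if $T\ge1$.

(b) \emph{$B^\sharp$ has type $(p_1,p_2;0)$ for $2\le p_1,p_2\le6$.} The kernel $K^\sharp(t)$ has $L^{6/5}\to L^6$ norm $O(1/T)$ and is supported in $d\le3\sqrt T$. Apply H\"older's inequality on cubes of side $\sqrt T$, and sum over the cubes.

(c) \emph{$B$ and $B^\sharp$, and hence $B^\flat$, have type $(2,2;-\frac52)$.} For $T\le1$ we have $m_T\sim1$, and this follows from unitarity and (b). For $T\ge1$, the sum of $(T^{2/3}/R)^{5/4}R^{3/2}$ over dyadic $1\le R\lesssim T^{2/3}$ is $O(T)$. With $\Omega=\{|x|\le8T^{2/3}\}$, Lemma \ref{smooth} thus gives
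\[
\|m_T^{5/2}U(t)f\|_{L^2(I;L^2)}^2\lesssim T\|f\|_2^2,\qquad\|\one_\Omega m_T^{5/2}\cE_0m_T^{5/2}\one_\Omega\|_{2\to2}\lesssim T .
\]
The first bound proves the claim for $B$. The second is stable under multiplication of the kernel by $\chi(d/\sqrt{|t|})$, and handles the part of $B^\sharp$ with $|y|\le5T^{2/3}$. On the other part both weights are $\sim1$, and (b) applies.

Interpolating (a) and (c), $B^\flat$ has type $(p,p;1-\frac7p)$. Since $m_T\ge1$, it has type $(p,p;0)$ for $2\le p\le7$. By (b), $B$ then has type $(4,4;0)$. Summing over dyadic scales up to $O(T)$ gives
\[
\|\one_\Gamma U(t)f\|_{L^2(I;L^4)}\lesssim T^{1/8}\|f\|_2 .
\]
Together with unitarity, this shows that $B$ has types $(4,2;0)$ and $(2,4;0)$. By (b), so does $B^\flat$.

The triangle with vertices $(\frac17,\frac17)$, $(\frac14,\frac12)$, $(\frac12,\frac14)$ contains $(\frac16,\frac16)$ in its interior. So $B^\flat$ has type $(p_1,p_2;0)$ for all $(p_1,p_2)$ near $(6,6)$. These are the estimates of \cite[Lemma 4.1]{KT}. The bilinear interpolation argument of Keel and Tao \cite[\S6]{KT} uses only these estimates, and gives
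\[
\sum_T|B_T^\flat(F,G)|\lesssim\|F\|_{L^2L^{6/5}}\|G\|_{L^2L^{6/5}} .
\]
This proves \eqref{bil} and Theorem \ref{stri}.\qed

\end{document}
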